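\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\title[On the co-word problem of torsion groups]{On the co-word problem of the Grigorchuk group and other torsion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{obs}[thm]{Observation}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\der}{\Rightarrow}

\begin{document}

\begin{abstract}
We prove that a finitely generated torsion group with context-free co-word problem is finite. In particular, the co-word problem of the Grigorchuk group is not context-free. More generally, we show that every context-free subset of a finitely generated torsion group is a union of cosets of a finite index normal subgroup.
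\end{abstract}

\maketitle

\section{Introduction}

A finite generating set of a group splits the words in the generators into two languages: the word problem, consisting of the words that represent the identity, and its complement, the co-word problem. The word problem is regular exactly for the finite groups \cite{Ani71}, and it is context-free exactly for the virtually free groups \cite{MS83}, \cite{Dun85}. The groups with context-free co-word problem, or coCF groups, were introduced by Holt, Rees, R\"over, and Thomas in \cite{HRRT05}. This much larger class is closed under finite direct products and finitely generated subgroups, and Lehnert and Schweitzer showed in \cite{LS07} that it contains Thompson's group $V$. Lehnert's conjecture, in the form given in \cite{BMN16}, predicts that every coCF group embeds in $V$.

The finitely generated subgroups of $V$ were recently characterized in \cite{BDPR26} and \cite{Jas26}, and the orders of elements of coCF groups were studied in \cite{BBIP26}. There are still few ways to prove that a group is not coCF. The method of \cite{HRRT05} applies Parikh's theorem to products of powers of fixed elements, and it gives no information about torsion groups.

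The standard test case is the Grigorchuk group. Holt and R\"over proved in \cite{HR06} that its co-word problem is indexed. Ciobanu, Elder, and Ferov improved this to ET0L in \cite{CEF18}, and Bishop and Elder extended their result to bounded automata groups in \cite{BE19}. On the other hand, R\"over showed in \cite{Rov99} that torsion subgroups of $V$ are locally finite. A positive answer to the following question would therefore refute Lehnert's conjecture.

\begin{quest}[see \cite{BMN16}, \cite{CEF18}]
Is the co-word problem of the Grigorchuk group context-free?
\end{quest}

\begin{thm}[see Corollary~\ref{cor:grigorchuk}]
Neither the Grigorchuk group nor any Gupta--Sidki $p$-group has a context-free co-word problem.
\end{thm}

The proof uses only that these groups are infinite, finitely generated, and torsion. It thus extends R\"over's theorem from $V$ to all coCF groups.

\begin{thm}[see Corollary~\ref{cor:burnside}]
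Every torsion subgroup of a coCF group is locally finite.
\end{thm}

Both results come from a description of all context-free subsets, a notion studied by Herbst in \cite{Her91}.

\begin{defn}
A subset $R$ of a finitely generated group is \textbf{context-free} if the words representing elements of $R$ form a context-free language.
\end{defn}

\begin{thm}[see Corollary~\ref{cor:subsets}]
A subset of a finitely generated torsion group is context-free if and only if it is a union of cosets of a finite index normal subgroup.
\end{thm}

The proof borrows the notion of an infra-direct product from Skipper and Wesolek \cite{SW18}. To compute the Cantor--Bendixson rank of the space of subgroups of the Grigorchuk group, they sort subgroups by their coordinate projections. Either some projection is small, or the subgroup is an infra-direct product, which they analyze through the kernels of the projections. We sort in a similar way certain subgroups of $G\times G$ that come from a grammar: in a torsion group $G$, the pairs of words that can be pumped around a nonterminal form such a subgroup. A kernel of finite index lets us move a word through a whole coset. When no kernel has finite index, we build words that the grammar cannot derive. This gives our main technical result.

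\begin{thm}[see Theorem~\ref{thm:main}]
Let $G$ be a finitely generated torsion group and $L$ a context-free language over its generators. There is a finite index normal subgroup $G_0$ such that, if $L$ contains every word representing $g$, then every element of $gG_0$ is represented by a word of $L$.
\end{thm}

In \cite{SW18} the kernels are controlled by assuming that $G$ is just infinite. We make no such assumption, and our proof needs none of the theorems of that paper. We use instead that an infinite finitely generated torsion group has one end; playing ends against triangulations is an idea of Muller and Schupp \cite{MS83}. Lehnert's conjecture itself is not settled here.

\section{Preliminaries}

Throughout Sections 2--5, $G$ is a finitely generated torsion group and $\Sigma$ is a non-empty finite generating set. We will use without comment that every submonoid of $G$ or of $G\times G$ is a subgroup.

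\subsection{Words and codes}

For a set of words $U$, we write $U^*$ for the set of concatenations of words of $U$, and $U^+$ for the set of concatenations with at least one term. The \textbf{value} of $w\in\Sigma^*$ in $G$ is denoted by $\ol w$. The \textbf{positions} of $w$ are the integers $0,\dots,|w|$. The factor of $w$ between positions $i\leq j$ is $w[i,j]$, and $w(i):=\ol{w[0,i]}$.

Let $E_r$ be the ball of radius $r$ about $1$ in the word metric of $G$. For $M\leq G$, let $d_M$ be the metric of the Schreier graph $M\backslash G$. Left multiplication by $g$ is an isometry from $M\backslash G$ to $gMg^{-1}\backslash G$.

\begin{defn}
A \textbf{code} is a non-empty finite set $U\subseteq\Sigma^+$ whose values generate a finite index subgroup $G_U$ of $G$. A code $U'$ \textbf{refines} $U$ if $U'\subseteq U^+$. A \textbf{$U$-factor} is a factor of a word in $U^*$.
\end{defn}

No unique factorization is required of a code.

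\begin{obs}\label{obs:codes}
Let $U$ be a code.
\begin{enumerate}
\item If $U'$ refines $U$, then every $U'$-factor is a $U$-factor.
\item Every element of $G_U$ is the value of arbitrarily long words in $U^+$.
\item Every finite index subgroup of $G_U$ equals $G_{U'}$ for some refinement $U'$.
\item If $z\in U^+$ and $\ol z=1$, then $zU:=\{zu\mid u\in U\}$ refines $U$, and every sufficiently long $zU$-factor contains $z$.
\end{enumerate}
\end{obs}

\subsection{Context-free grammars}

For background, see \cite{HU79}. The non-empty words of a context-free language are generated by a grammar in Chomsky normal form. Such a grammar has finitely many nonterminals, one of which is the start symbol, and rules of the forms $A\to BC$ and $A\to s$ with $s\in\Sigma$. All our grammars have this form. We write $\der$ for derivation in zero or more steps and $L(A)$ for the set of words derived from $A$. Nonterminals with $L(A)=\emptyset$ are discarded.

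A derivation of a word $w$ is recorded by a \textbf{parse tree}. Each node is an interval $[i,j]$ of positions, labeled by a nonterminal that derives $w[i,j]$. Leaves have length one, and every other node $[i,j]$ has two children $[i,e]$ and $[e,j]$. If $[i',j']$ has label $C$ and descends from $[i,j]$ with label $B$, then $B\der w[i,i']\,C\,w[j',j]$.

Say that $B$ reaches $C$ if $B\der uCv$ for some $u,v\in\Sigma^*$. A \textbf{class} is an equivalence class of nonterminals under mutual reachability. A nonterminal is \textbf{below} a class $\mc C$ if it is reached from $\mc C$ but is not in $\mc C$. In a parse tree whose root has its label in $\mc C$, the nodes labeled in $\mc C$ form a subtree containing the root, and all other labels are below $\mc C$.

\begin{defn}
A class is \textbf{branching} if it contains all three nonterminals of some rule $B\to CD$. Otherwise it is \textbf{linear}.
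\end{defn}

\subsection{Generalities on groups}

A subset of $G$ is \textbf{thin} if it is covered by finitely many sets $aHb$ with $a,b\in G$ and $H$ a subgroup of infinite index. Thin sets are stable under finite unions, inversion, and translation on either side.

\begin{thm}[B.~H.~Neumann, \cite{Neu54}]\label{thm:neumann}
A group is not the union of finitely many cosets of subgroups of infinite index.
\end{thm}

It follows that a thin set contains no finite index subgroup.

By Stallings' theorem \cite{Sta71}, a finitely generated group with more than one end is a non-trivial amalgam or an HNN extension, so it has an element of infinite order. We record the consequence that we need.

\begin{thm}[Stallings]\label{thm:ends}
In a locally finite Cayley graph of an infinite torsion group, the complement of any finite set has exactly one infinite component.
\end{thm}

Let $\psi_1,\psi_2:G\times G\to G$ be the projections. For $P\leq G\times G$, the \textbf{kernels} of $P$ are
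\[
N_1(P):=\{g\mid (g,1)\in P\}\quad\text{and}\quad N_2(P):=\{g\mid (1,g)\in P\}.
\]
The group $N_k(P)$ is normal in $\psi_k(P)$.

\begin{defn}
Following \cite{SW18}, we call $P$ an \textbf{infra-direct product} if both of its projections have finite index in $G$. We call $P$ \textbf{tight} if both of its kernels have infinite index in $G$.
\end{defn}

Every subgroup of a tight group is tight.

\section{Infra-direct products from grammars}

Fix a grammar over $\Sigma$.

\subsection{Pumping groups}

\begin{defn}
The \textbf{pumping group} of a nonterminal $A$ is
\[
P_A:=\{(\ol u,\ol v^{\,-1})\mid u,v\in\Sigma^*\text{ and }A\der uAv\}.
\]
\end{defn}

If $A\der uAv$ and $A\der u'Av'$, then $A\der uu'Av'v$. Thus $P_A$ is a submonoid of $G\times G$, and so it is a subgroup.

\begin{lem}\label{lem:loose}
There is a finite index normal subgroup $G_0\leq G$ with the following property. If a derivation of $w$ from the start symbol uses a nonterminal whose pumping group is not tight, then every element of $\ol wG_0$ is the value of a word generated by the grammar.
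\end{lem}
\begin{proof}
Take $G_0$ to be normal, of finite index, and contained in each kernel $N_k(P_A)$ that has finite index. Say that $w=pyq$, where the start symbol derives $pAq$, $y\in L(A)$, and $P_A$ is not tight.

Suppose that $G_0\leq N_1(P_A)$. For each $h\in G_0$, there is a derivation $A\der uAv$ with $\ol u=h$ and $\ol v=1$. The grammar generates $puyvq$, whose value is $(\ol p h\ol p^{\,-1})\ol w$. These values fill $G_0\ol w=\ol wG_0$. The case $G_0\leq N_2(P_A)$ is symmetric.
\end{proof}

Choose a representative in each class. For every nonterminal $B$, with representative $A$, fix derivations
\[
A\der u_B\,B\,v_B\quad\text{and}\quad B\der u'_B\,A\,v'_B.
\]
Let $r_0$ bound the lengths of all the words so chosen, and put
\[
\Pi:=\bigcup_A\,(E_{r_0}\times E_{r_0})\,P_A\,(E_{r_0}\times E_{r_0}),
\]
where $A$ ranges over the representatives.

\begin{lem}\label{lem:Pi}
The following hold.
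\begin{enumerate}
\item If $B$ and $C$ lie in one class and $B\der uCv$, then $(\ol u,\ol v^{\,-1})\in\Pi$.
\item If all pumping groups are tight and $X\subseteq G$ is finite, then the set
\[
T_X:=\{g\in G\mid (g,x^{-1})\in\Pi\text{ or }(x,g^{-1})\in\Pi\text{ for some }x\in X\}
\]
is thin.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), the representative $A$ derives $u_Buu'_C\,A\,v'_Cvv_B$. For (2), fix $h\in G$. The set $\{g\mid (g,h)\in P_A\}$ is empty or a coset of $N_1(P_A)$, and $\{g\mid (h,g)\in P_A\}$ is empty or a coset of $N_2(P_A)$. The set $T_X$ is covered by finitely many translates of such sets and of their inverses.
\end{proof}

\subsection{Structure results}

For a branching class, the pumping group also controls the values of the derived words.

\begin{lem}\label{lem:branching}
Let $\mc C$ be a branching class with representative $A$, and put $H:=\psi_1(P_A)$ and $N:=N_1(P_A)$.
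\begin{enumerate}
\item The group $\psi_2(P_A)$ is conjugate to $H$.
\item There is $K_0$ with the following property. Suppose that $B\in\mc C$ and that $[i,j]$ is a node, labeled in $\mc C$, of a parse tree of a word $x$ from $B$. Then there is $a\in H$ such that $\ol u_B\,x(i)$ and $\ol u_B\,x(j)$ both lie in $NaE_{K_0}$.
\end{enumerate}
\end{lem}
\begin{proof}
As $\mc C$ is branching, $A\der pAqAr$ for some $p,q,r\in\Sigma^*$. Fix $y_0\in L(A)$ and set $c:=\ol y_0$. For $y\in L(A)$, the group $P_A$ contains $(\ol p\,\ol y\,\ol q,\ol r^{\,-1})$ and $(\ol p\,c\,\ol q,\ol r^{\,-1})$, so $\ol p\,\ol yc^{-1}\ol p^{\,-1}\in N$. Since $A\der pAqy_0r$, the element $\ol p$ lies in $H$ and hence normalizes $N$. Therefore $\ol y\in Nc$. Exchanging the roles of the two copies of $A$ gives $\ol y\in cN_2(P_A)$ in the same way. Thus
\begin{equation}\label{eq:coset}
\ol y\in Nc\cap cN_2(P_A)\quad\text{for all }y\in L(A).
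\end{equation}

If $(g,h)\in P_A$, then $gch^{-1}$ is the value of a word in $L(A)$. By \eqref{eq:coset}, $chc^{-1}\in H$ and $c^{-1}gc\in\psi_2(P_A)$. This proves (1).

For (2), let $C$ be the label of $[i,j]$ and set $g:=\ol u_B\,x(i)$. There are derivations from $A$ to $A$ whose left words are $u_B\,x[0,i]\,u'_C$ and $u_Cu'_C$. Hence $g\ol{u'_C}$ and $\ol u_C\ol{u'_C}$ lie in $H$, so $g=a\ol u_C$ with $a\in H$. The word $u_C\,x[i,j]\,v_C$ belongs to $L(A)$, and \eqref{eq:coset} gives
\[
\ol u_B\,x(j)=a\,\ol u_C\,\ol{x[i,j]}\in aNc\,\ol v_C^{\,-1}=Nac\,\ol v_C^{\,-1}.
\]
We may take $K_0:=r_0+|y_0|$.
\end{proof}

\begin{cor}\label{cor:alternative}
Let $A$ represent a branching class and suppose that $P_A$ is tight. Then either
\begin{enumerate}[(a)]
\item both projections of $P_A$ have infinite index in $G$, or
\item $P_A$ is an infra-direct product, and $\psi_1(P_A)/N_1(P_A)$ is infinite.
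\end{enumerate}
\end{cor}

\section{On grammars with tight pumping groups}

In this section, every pumping group of the grammar is assumed to be tight.

\begin{defn}
Let $U$ be a code. A nonterminal is \textbf{$U$-short} if it derives only finitely many $U$-factors. A class is \textbf{ready for $U$} if every nonterminal below it is $U$-short.
\end{defn}

Both properties pass to refinements of $U$. We will show that a class which is ready for $U$ becomes short after a suitable refinement. The linear classes are treated first, followed by the two cases of Corollary~\ref{cor:alternative}.

\subsection{Linear classes}

A derivation inside a linear class reads a word from both ends at once. The next definition keeps only the features of this process that we need.

\begin{defn}
Let $\ell\geq1$. An \textbf{$\ell$-ladder} in a word $w$ is a sequence of intervals $[i_0,j_0]\supseteq\dots\supseteq[i_n,j_n]$ such that $i_{t+1}-i_t\leq\ell$ and $j_t-j_{t+1}\leq\ell$ for all $t<n$, and
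\[
\bigl(\,\ol{w[i_s,i_t]},\ \ol{w[j_t,j_s]}^{\,-1}\bigr)\in\Pi\quad\text{for all }s\leq t.
\]
Its \textbf{sides} are $[i_0,i_n]$ and $[j_n,j_0]$. For $s\leq t$, the intervals $[i_s,i_t]$ and $[j_t,j_s]$ are \textbf{segments} of the respective sides, and each is the \textbf{partner} of the other.
\end{defn}

A segment always comes with its indices $s$ and $t$, so its partner is well defined. Monotonicity of the two sequences of endpoints gives the following.

\begin{obs}\label{obs:partners}
Let $I$ and $I'$ be segments of the same side.
\begin{enumerate}
\item If $I$ ends strictly before $I'$ begins, then the partner of $I'$ ends no later than the partner of $I$ begins.
\item If $I'$ lies in the interior of $I$, then the partner of $I'$ is contained in the partner of $I$.
\end{enumerate}
\end{obs}

\begin{lem}\label{lem:escape}
Let $U$ be a code, $\ell\geq1$, and $X\subseteq G$ finite. There is $z\in U^+$ with $\ol z=1$ such that every occurrence of $z$ in a side of an $\ell$-ladder contains, in its interior, a segment of that side whose partner has value outside $X$.
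\end{lem}
\begin{proof}
The set $E_\ell T_XE_\ell$ is thin by Lemma~\ref{lem:Pi}, so it does not contain $G_U$. Choose $u\in U^+$ with $|u|\geq\ell$ and $\ol u\notin E_\ell T_XE_\ell$. Put $z:=u^m$, where $m\geq3$ is a multiple of the order of $\ol u$.

Given an occurrence of $z$ in a side, let $[a,b]$ be its second copy of $u$. Consecutive endpoints along that side differ by at most $\ell$. Some segment therefore begins in $(a-\ell,a]$ and ends in $[b,b+\ell)$. This segment lies in the interior of the occurrence of $z$. Its value belongs to $E_\ell\ol uE_\ell$ and hence not to $T_X$. By the definition of $T_X$, the value of its partner is not in $X$.
\end{proof}

The two sides of a ladder are read in opposite directions. We exploit this by repeating three words of increasing size in a fixed cyclic order.

\begin{lem}\label{lem:ladders}
For every code $U$ and $\ell\geq1$, there is a refinement $U'$ such that the sides of the $\ell$-ladders in words of $(U')^*$ have bounded length.
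\end{lem}
\begin{proof}
We apply Lemma~\ref{lem:escape} three times. Let $z_1$ be given by $X=\{1\}$. Let $z_2$ be given by the set of values of factors of words in $\{z_1\}^*$, and let $z_3$ be given by the set of values of factors of words in $\{z_1,z_2\}^*$. These sets are finite because $\ol z_1=\ol z_2=1$. Put
\[
m_2:=|z_3|+1,\qquad m_1:=2|z_3|+m_2|z_2|+\max_{u\in U}|u|+1,
\]
and
\[
U':=\{z_3\,z_1^{m_1}z_2^{m_2}\,u\mid u\in U\}.
\]
Take an $\ell$-ladder in $w\in(U')^*$. It is enough to prove that neither side contains a factor $z_1^{m_1}z_2^{m_2}$.

Assume that one side does. In each of these $m_1$ copies of $z_1$ and $m_2$ copies of $z_2$, choose a segment as in Lemma~\ref{lem:escape}. By Observation~\ref{obs:partners}, the partners of the chosen segments have no letters in common and occur in the reverse order. Let $I$ be the segment of the same side that runs between the least and the greatest index used, and let $J$ be its partner. The segment $I$ lies within $z_1^{m_1}z_2^{m_2}$, and $J$ contains the partners of all the chosen segments.

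The interval $J$ contains no occurrence of $z_3$. Otherwise, Lemma~\ref{lem:escape} would give a segment in the interior of $J$ whose partner is not a factor of any word in $\{z_1,z_2\}^*$, although this partner lies in $I$. Hence $J$ lies within a part of $w$ of the form
\[
z_3\,z_1^{m_1}\,z_2^{m_2}\,u\,z_3,
\]
where the final $z_3$ may be absent.

Fewer than $m_1$ letters of this part lie outside $z_1^{m_1}$. The partners of the $m_1$ segments chosen in copies of $z_1$ are non-empty, so one of them contains a letter of $z_1^{m_1}$. The partners of the $m_2$ segments chosen in copies of $z_2$ all come before it, and so they lie in the initial $z_3z_1^{m_1}$. None of them is a factor of $z_1^{m_1}$, by the choice of $z_2$. Each therefore contains a letter of the initial $z_3$. This gives $m_2\leq|z_3|$, a contradiction.
\end{proof}

\begin{prop}\label{prop:linear}
If a linear class $\mc C$ is ready for $U$, then its members are $U'$-short for some refinement $U'$.
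\end{prop}
\begin{proof}
Let $\ell\geq1$ bound the lengths of the $U$-factors derived from nonterminals below $\mc C$, and take $U'$ from Lemma~\ref{lem:ladders}. Suppose that a member of $\mc C$ derives a factor $x$ of $w\in(U')^*$. In a parse tree of $x$, the nodes labeled in $\mc C$ form a path starting at the root, and all other nodes have length at most $\ell$. By Lemma~\ref{lem:Pi}, this path is an $\ell$-ladder in $w$. Its sides have bounded length and its last interval has length at most $2\ell$, so $|x|$ is bounded.
\end{proof}

\subsection{Projections of infinite index: Case (a)}

\begin{prop}\label{prop:case_a}
Let $\mc C$ be a branching class as in case (a) of Corollary~\ref{cor:alternative}. If $\mc C$ is ready for $U$, then its members are $U'$-short for some refinement $U'$.
\end{prop}
\begin{proof}
Let $H$ and $K_0$ be as in Lemma~\ref{lem:branching}. Let $\ell$ bound the lengths of the $U$-factors derived from nonterminals below $\mc C$, and put $K:=K_0+\ell$.

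Suppose that $B\in\mc C$ derives a $U$-factor $x$, and fix a parse tree. Given a position $t$, take a lowest node labeled in $\mc C$ that contains $t$. Either this node is a leaf, or $t$ lies in a child of length at most $\ell$. In both cases, $t$ is within $\ell$ of an endpoint of the node. Lemma~\ref{lem:branching} now gives $\ol u_B\,x(t)\in HE_K$. Every factor of $x$ thus has its value in the thin set $E_KHE_K$.

Choose $u\in U^+$ with $\ol u\notin E_KHE_K$, and let $z$ be a positive power of $u$ with value $1$. No $U$-factor derived from a member of $\mc C$ contains $z$. By Observation~\ref{obs:codes}, the refinement $U':=zU$ is as required.
\end{proof}

\subsection{Infra-direct products: Case (b)}

In this case, a parse tree will give a triangulation of a path in an infinite quotient of a finite index subgroup of $G$.

\begin{defn}
Let $d$ be a pseudometric on the positions of a word with $d(i,j)\leq|i-j|$, and let $k\geq1$. An interval $[i,j]$ is \textbf{$k$-triangulable} if $d(i,j)\leq k$ and either $j-i\leq k$, or there is $i<e<j$ such that $[i,e]$ and $[e,j]$ are $k$-triangulable.
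\end{defn}

\begin{lem}\label{lem:fan}
If $[i,j]$ is $k$-triangulable and $i\leq e\leq j$, then $[i,e]$ is a concatenation of at most $j-e+2$ intervals that are $2k$-triangulable. Symmetrically, $[e,j]$ is a concatenation of at most $e-i+2$ such intervals.
\end{lem}
\begin{proof}
Split $[i,j]$ repeatedly, each time keeping a part that contains $e$. We obtain $k$-triangulable intervals $[i,j]=[i_0,j_0]\supseteq\dots\supseteq[i_n,j_n]$ with $j_n-i_n\leq k$. At each step one endpoint moves, and the discarded part is $k$-triangulable.

Suppose that $j_t$ is constant for $s\leq t\leq s'$. Then $d(i_s,i_t)\leq2k$ for all these $t$, so induction on $t$ shows that $[i_s,i_{s'}]$ is $2k$-triangulable. The endpoint $j_t$ takes at most $j-e+1$ values, so $[i,i_n]$ is a concatenation of at most that many $2k$-triangulable intervals. The remaining interval $[i_n,e]$ has length at most $k$.
\end{proof}

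For the next lemma, let $Z$ be an infinite torsion group and $U$ a finite alphabet. Let $\pi:U^*\to Z$ be a homomorphism such that $\pi(U)$ is a symmetric generating set. Write $\|v\|$ for the word length of $\pi(v)$ with respect to $\pi(U)$. We equip a word $v\in U^*$ with the pseudometric $d(i,j):=\|v[i,j]\|$, so that we may speak of $k$-triangulable words.

\begin{lem}\label{lem:loop}
For every $k\geq1$, there is $y\in U^+$ with $\pi(y)=1$ such that every $k$-triangulable factor of a power of $y$ is shorter than $y$.
\end{lem}
\begin{proof}
The Cayley graph of $Z$ is infinite, locally finite, and vertex transitive, so it contains a bi-infinite geodesic $\gamma$ with $\gamma(0)=1$. By Theorem~\ref{thm:ends}, some path $\delta$ joins $\gamma(3k)$ to $\gamma(-3k)$ through vertices at distance at least $3k$ from $1$. Let $y$ label the loop that follows $\gamma$ from $\gamma(-3k)$ to $\gamma(3k)$ and returns along $\delta$. Call the $4k$ letters of $y$ between $\gamma(-2k)$ and $\gamma(2k)$ \textbf{central}.

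Assign to each position on the loop a residue $\theta$ modulo $4k$. At $\gamma(a)$ with $|a|\leq2k$, set $\theta:=a$, and at all other positions, set $\theta:=2k$. The number $n$ of central letters in a factor of a power of $y$ is congruent to the change of $\theta$ across that factor.

Suppose that the two ends of the factor are at distance at most $k$. If both ends lie on the part of the loop along $\gamma$, then the change of $\theta$ is represented by an integer in $[-k,k]$, since $\gamma$ is a geodesic. If one end lies on $\delta$, then both are at distance at least $2k$ from $1$, and the change is zero. In either case, $n$ is congruent modulo $4k$ to an integer in $[-k,k]$. In particular, $n\leq2k$ implies $n\leq k$.

Induction on length now shows that every $k$-triangulable factor has at most $k$ central letters. A factor of length at least $|y|$ has at least $4k$ of them.
\end{proof}

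We return to the group $G$. For $M\leq G$, call an interval of $w\in\Sigma^*$ \textbf{$(M,K)$-triangulable} if it is $K$-triangulable for $d(i,j):=d_M(Mw(i),Mw(j))$.

\begin{lem}\label{lem:triangulable}
Let $U$ be a code, let $M\leq G$ be a subgroup of infinite index normalized by $G_U$, and let $K\geq1$. There is a refinement $U'$ such that the $(M,K)$-triangulable intervals in words of $(U')^*$ have bounded length.
\end{lem}
\begin{proof}
Adding powers of its members to $U$ does not change $U^+$, so we may assume that the set of values of $U$ is symmetric. The quotient $Z:=G_U/(M\cap G_U)$ is an infinite torsion group. We regard $U$ as an alphabet, with the natural map $\pi:U^*\to Z$.

We first reduce to words over $U$. Fix a factorization of $w\in U^*$, and round each position down to a boundary between $U$-letters. This moves positions by a bounded amount. If $h,h'\in G_U$ are the prefix values at two boundaries, then $d_M(Mh,Mh')=d_M(M,Mh^{-1}h')$, because $h$ normalizes $M$. The group $Z$ injects into the locally finite graph $M\backslash G$, so a bound on this distance bounds the word length of the image of $h^{-1}h'$ in $Z$. By induction on length, there is thus $k\geq K$, independent of $w$, such that every $(M,K)$-triangulable interval rounds to a $k$-triangulable word over $U$. It suffices to find $U'$ for which the $k$-triangulable factors of $(U')^*$ have bounded length. For the rest of the proof, factors and lengths refer to the alphabet $U$.

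Let $y$ be given by Lemma~\ref{lem:loop} for the constant $2k$. Choose $c_0\in U^+$ with $\|c_0\|>2|y|+k+1$, and put $Y:=\{c_0\}\cup c_0U$. The values of $Y$ generate $G_U$, and $\|c\|>2|y|+k$ for every $c\in Y$. Set
\[
D:=|c_0|+1\quad\text{and}\quad\lambda:=(D+2)|y|+D+k.
\]
Take a multiple $m$ of the order of $\ol y$ in $G$ with $m|y|>2\lambda$. Then
\[
U':=\{y^mc\mid c\in Y\}
\]
is a refinement of $U$.

Let $v$ be a $k$-triangulable factor of a word in $(U')^*$ with $|v|\leq2\lambda$. It meets at most one of the displayed subwords $c$, since consecutive ones are separated by $y^m$. It cannot contain the whole of $c$. Indeed, we would then have $v=v_1cv_2$ with $v_1$ a suffix and $v_2$ a prefix of $y^m$, so that
\[
\|v\|\geq\|c\|-2|y|>k.
\]
Hence $v$ consists of a factor of $y^m$ together with at most $D$ further letters, all at one end. By Lemma~\ref{lem:fan}, this factor of $y^m$ is a concatenation of at most $D+2$ words that are $2k$-triangulable. Each of them is shorter than $y$. We conclude that $|v|\leq\lambda$.

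No $k$-triangulable factor therefore has length in $(\lambda,2\lambda]$. There is no longer one either, since splitting it repeatedly and keeping the longer part would produce a length in that range.
\end{proof}

\begin{prop}\label{prop:case_b}
Let $\mc C$ be a branching class as in case (b) of Corollary~\ref{cor:alternative}. If $\mc C$ is ready for $U$, then its members are $U'$-short for some refinement $U'$.
\end{prop}
\begin{proof}
Let $H$, $N$, and $K_0$ be as in Lemma~\ref{lem:branching}. Let $\ell\geq1$ bound the lengths of the $U$-factors derived from nonterminals below $\mc C$, and put $K:=2K_0+\ell$. The subgroup $N$ has infinite index and is normal in the finite index subgroup $H$. It thus has finitely many conjugates, all normalized by the normal core of $H$. After refining $U$, we may assume that $G_U$ lies in this core. Applying Lemma~\ref{lem:triangulable} to the conjugates in turn, we obtain a refinement $U'$ and a bound on the lengths of $(M,K)$-triangulable intervals in words of $(U')^*$, valid for every conjugate $M$ of $N$.

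Suppose that $B\in\mc C$ derives $x=w[e,e']$ with $w\in(U')^*$. Put $g:=\ol u_B\,w(e)^{-1}$ and $M:=g^{-1}Ng$. For each position $t$ of $x$, we have $\ol u_B\,x(t)=g\,w(e+t)$. If $[i,j]$ is a node labeled in $\mc C$ of a parse tree of $x$, then Lemma~\ref{lem:branching} yields
\[
d_M\bigl(Mw(e+i),Mw(e+j)\bigr)=d_N\bigl(N\ol u_B\,x(i),N\ol u_B\,x(j)\bigr)\leq2K_0.
\]
All other nodes have length at most $\ell$. The parse tree therefore shows that $[e,e']$ is $(M,K)$-triangulable, and so $|x|$ is bounded.
\end{proof}

\section{The structure of context-free subsets}

The three propositions of the previous section cover all classes, and we can now combine them.

\begin{thm}\label{thm:tight}
If all pumping groups of a grammar are tight, then every $g\in G$ is the value of a non-empty word that the grammar does not generate.
\end{thm}
\begin{proof}
List the classes so that each comes after all classes below it. Starting from the code $\Sigma$, apply Proposition~\ref{prop:linear}, \ref{prop:case_a}, or \ref{prop:case_b} to each class in turn. The result is a code $U$ for which every nonterminal is $U$-short. Let $\ell\geq1$ bound the lengths of all $U$-factors derived from nonterminals, and let $z$ be given by Lemma~\ref{lem:escape} for $U$, $\ell$, and $X=\{1\}$.

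Fix a word $v$ with value $g$. The word $w:=vz^n$ also has value $g$, and we claim that it is not generated when $n$ is large. Suppose that it has a parse tree, and follow the path from the root to the first letter of $z^n$. Each node hanging to the right of this path is a $U$-factor and so has length at most $\ell$. The right endpoint along the path thus decreases from $|w|$ to $|v|+1$ in steps of size at most $\ell$.

Along the path, the left endpoint changes at most $|v|$ times, and the class of the label changes fewer times than there are classes. Neither bound depends on $n$. For large $n$, there is consequently a stretch of the path on which the left endpoint and the class are constant, while the right endpoint passes over a full copy of $z$. By Lemma~\ref{lem:Pi}, this stretch is an $\ell$-ladder. Its left side is empty and its right side contains $z$. This contradicts the choice of $z$, since the empty word has value $1$.
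\end{proof}

\begin{thm}\label{thm:main}
Let $G$ be a finitely generated torsion group and $L\subseteq\Sigma^*$ a context-free language. There is a finite index normal subgroup $G_0\leq G$ such that, if $L$ contains every word with value $g$, then every element of $gG_0$ is the value of a word in $L$.
\end{thm}
\begin{proof}
Take a grammar for the non-empty words of $L$, and let $G_0$ be given by Lemma~\ref{lem:loose}. Form a second grammar by deleting the nonterminals whose pumping groups are not tight, along with the rules involving them, and then discarding the nonterminals that no longer derive a word. If the start symbol is lost, the second grammar generates nothing. Deleting rules can only shrink pumping groups, so all pumping groups of the second grammar are tight.

Suppose that $L$ contains every word with value $g$. By Theorem~\ref{thm:tight}, some non-empty word $w$ with value $g$ is not generated by the second grammar. Since $w\in L$, it has a derivation in the first grammar, and that derivation must use a nonterminal whose pumping group is not tight. Lemma~\ref{lem:loose} completes the proof.
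\end{proof}

\begin{cor}\label{cor:subsets}
For a subset $R$ of a finitely generated torsion group $G$, the following are equivalent:
\begin{enumerate}
\item $R$ is context-free.
\item $R$ is a union of cosets of a finite index normal subgroup of $G$.
\item The words with value in $R$ form a regular language.
\end{enumerate}
\end{cor}
\begin{proof}
(1)$\Rightarrow$(2). Theorem~\ref{thm:main}, applied to the language of words with value in $R$, gives $RG_0=R$.

(2)$\Rightarrow$(3). The Cayley graph of the finite quotient is an automaton accepting this language.

(3)$\Rightarrow$(1). Regular languages are context-free.
\end{proof}

The torsion hypothesis cannot be dropped. For example, the positive integers form a context-free subset of $\Zb$.

\section{Applications}

We first take $R$ to be the set of non-trivial elements.

\begin{cor}\label{cor:burnside}
A finitely generated torsion group with context-free co-word problem is finite. Consequently, every torsion subgroup of a coCF group is locally finite.
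\end{cor}
\begin{proof}
By Corollary~\ref{cor:subsets}, the set $G\setminus\{1\}$ is a union of cosets of a finite index subgroup. So is its complement $\{1\}$, and hence $G$ is finite. The second claim follows because finitely generated subgroups of coCF groups are coCF \cite{HRRT05}.
\end{proof}

The Grigorchuk group \cite{Gri80} and the Gupta--Sidki $p$-groups \cite{GS83} are infinite finitely generated torsion groups.

\begin{cor}\label{cor:grigorchuk}
The Grigorchuk group and the Gupta--Sidki $p$-groups are not coCF, and neither is any finitely generated group containing one of them. This includes R\"over's finitely presented simple group from \cite{Rov99}.
\end{cor}

Context-free languages are ET0L, and ET0L languages are indexed. As the co-word problem of the Grigorchuk group is ET0L \cite{CEF18}, we obtain a separation of the corresponding classes of groups.

\begin{cor}
The coCF groups form a proper subclass of the groups with ET0L co-word problem, and hence of the groups with indexed co-word problem.
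\end{cor}

Finally, Corollary~\ref{cor:subsets} applies to arbitrary subgroups, finitely generated or not. The last claim below uses the description of the isolated subgroups in \cite[Section 4.2]{SW18}.

\begin{cor}
Let $H$ be a subgroup of a finitely generated torsion group $G$. If $H$ or its complement is context-free, then $H$ has finite index, and conversely. For $G$ the Grigorchuk group or the Gupta--Sidki $3$-group, these subgroups are exactly those of Cantor--Bendixson rank zero in the space of subgroups of $G$.
\end{cor}

\end{document}
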